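\documentclass[a4paper,10pt]{article}

\usepackage{amssymb, amsmath, amsthm, enumerate}

\newcommand \la{\lambda}
\newcommand \ve{\varepsilon}
\newcommand \R{\mathbb R}
\newcommand \n{\mathfrak n}
\newcommand \cO{\mathcal O}
\newcommand \Ro{\mathring R}
\newcommand \<{\langle}
\renewcommand \>{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Einstein nilradicals and conformal infinities of Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Einstein nilradicals govern the behaviour at infinity of a large class of inhomogeneous Einstein metrics.
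A closed filtered manifold $M$ can be the conformal infinity of an Einstein metric only if its symbol algebras are
nilsolitons. Conversely, if they are, and if $\dim M$ exceeds a universal constant, then the product of $M$ and a short
circle is the conformal infinity of a complete Einstein metric on $M \times \R^2$. The manifold $M$ is arbitrary, and the
symbol may vary from point to point. As an application, we obtain complete Einstein metrics from generic distributions.
\end{abstract}

\section{Introduction}
\label{s:intro}

The subject of this paper is the role of Einstein solvmanifolds among all the Einstein manifolds of negative scalar
curvature. In the homogeneous case this role is understood. B\"ohm and Lafuente \cite{BL} proved the Alekseevskii
Conjecture, so every homogeneous example is a solvmanifold. By the work of Heber and Lauret \cite{H, L1, L2}, it is built
from a \emph{nilsoliton}, a metric nilpotent Lie algebra whose Ricci operator differs from a derivation by a multiple of
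the identity. An algebra carrying such an inner product is called an \emph{Einstein nilradical}. Nikolayevsky gave a convex
hull criterion for Einstein nilradicals with a simple Einstein derivation \cite{N1}, and later for algebras with a nice
basis \cite{N2}. A typical two-step nilpotent algebra is an Einstein nilradical \cite{Eb, N2}.

A few of these algebras are known to matter well beyond homogeneous geometry. The abelian and the Heisenberg algebras, with
their quaternionic and octonionic analogues, describe the geometry at infinity of the Einstein metrics of Cheng--Yau
\cite{CY}, Graham--Lee \cite{GL}, Biquard \cite{Bi} and Lee \cite{Lee}. Biquard and Mazzeo proposed to extend this
correspondence to other parabolic geometries \cite{BM1} and carried it out for products of rank-one spaces \cite{BM2}. In
all these results the model at infinity is a symmetric space. For non-symmetric models, the complete Einstein metrics we
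know of have a large symmetry group \cite{He1, He2, Th}; see also the Einstein extensions studied in \cite{AN}. This leaves
two questions:
\begin{enumerate}[(i)]
  \item which nilpotent geometries can occur at infinity of an Einstein manifold;
  \item given a closed manifold with such a geometry, is there a complete Einstein metric which realises it.
\end{enumerate}

A \emph{filtered manifold} is a manifold $M$ with subbundles $0=F_0 \subset F_1 \subset \ldots \subset F_l=TM$ and
\emph{weights} $0<w_1<\ldots<w_l$ such that the bracket of sections of $F_i$ and $F_j$ is a section of the largest $F_k$
with $w_k \le w_i+w_j$. The components of weight exactly $w_i+w_j$ make $\n_x=\bigoplus_i (F_i/F_{i-1})_x$ a nilpotent Lie
algebra, the \emph{symbol} at $x$. The operator $\phi$ acting on $F_i/F_{i-1}$ as $w_i$ is a derivation of every symbol.
We always multiply the weights by a common factor so that
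\[
\Tr \phi^2=\Tr \phi=:m .
\]
A \emph{graded metric} $\gamma$ is a smooth Euclidean structure on each of the bundles $F_i/F_{i-1}$. A splitting of the
filtration turns $\gamma$ into a Riemannian metric on $M$ and $\phi$ into an endomorphism of $TM$. Put
\begin{equation}\label{eq:ggamma}
g_\gamma=dr^2+\gamma(e^{r\phi}\,\cdot\,,e^{r\phi}\,\cdot\,).
\end{equation}
For $M$ closed, we say that $(M,\gamma)$ is the \emph{conformal infinity} of a metric $g$ on $(r_0,\infty)\times M$ if
$|g-g_\gamma|_{g_\gamma}\to 0$ uniformly as $r \to \infty$. We use the same term when $(r_0,\infty)\times M$ is the
complement of a compact set in a larger manifold. The notion does not depend on the splitting. Up to the substitution
$r \mapsto r+\psi(x)$, it is also unchanged when $\gamma$ is replaced by $\gamma(e^{\psi\phi}\cdot,e^{\psi\phi}\cdot)$.

Let $\ric_x$ be the Ricci operator of the metric Lie algebra $(\n_x,\gamma_x)$. We call $\gamma$ a \emph{nilsoliton
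structure} if, for some constant $\la>0$,
\begin{equation}\label{eq:sol}
\ric_x=\la(\phi-\id) \qquad \text{for all } x\in M.
\end{equation}
Every symbol is then an Einstein nilradical, and $\la$ can be given any positive value by scaling $\gamma$. On
$M\times S^1$ we use the product filtration in which the circle $S^1=\R/2\pi\mathbb Z$ has weight $1$.

Our main result answers (i), and answers (ii) up to a circle factor.

\begin{theorem}\label{t:main}
There is a universal constant $n_0$ with the following property. Let $M$ be a closed filtered manifold of dimension $n$,
with a graded metric $\gamma$.

\emph{1.} If $(M,\gamma)$ is the conformal infinity of an Einstein metric, then \eqref{eq:sol} holds with $\la=m$.

\emph{2.} If $n\ge n_0$, the following conditions are equivalent:
\begin{enumerate}[\rm(a)]
  \item equation \eqref{eq:sol} holds with $\la=m+1$;
  \item for some $\ell>0$, $(M\times S^1,\gamma+\ell^2d\theta^2)$ is the conformal infinity of an Einstein metric;
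  \item for all sufficiently small $\ell>0$, $(M\times S^1,\gamma+\ell^2d\theta^2)$ is the conformal infinity of a complete
  Einstein metric on $M\times\R^2$ with bounded curvature.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:scope}
Apart from the length of the circle, there is no smallness assumption. The structure on $M$ need not be close to a
homogeneous one, and the symbols at different points need not be isomorphic. Some extra factor is unavoidable in general,
since $M$ need not bound a compact manifold.

We have not settled the case $n<n_0$ with a single circle, and the value of $n_0$ given by our proof is very large. In low
dimensions the theorem applies to $M\times T^{n_0-n}$, with a flat torus of weight $1$. Hence \emph{in every dimension, a
closed manifold with a nilsoliton structure becomes the conformal infinity of a complete Einstein metric after
multiplication by a torus} (and a constant rescaling of $\gamma$).
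\end{remark}

Theorem~\ref{t:main} turns algebraic criteria for Einstein nilradicals into existence theorems for inhomogeneous Einstein
metrics. A \emph{pre-Einstein derivation} of $\n$ is a real semisimple derivation $\phi$ with $\Tr(\phi\psi)=\Tr\psi$ for
all derivations $\psi$. If its eigenvalues are simple, let $c_{ij}^k$ be the structure constants in an eigenbasis. Put
$\mathbf F=\{f_i+f_j-f_k: c_{ij}^k\ne0\}$, where $f_i$ is the standard basis for $\R^n$.

\begin{theorem}\label{t:appl}
A closed filtered manifold $M$ of dimension $n$ admits a nilsoliton structure in each of the following cases.

\emph{1.} All the pairs $(\n_x,\phi)$ are isomorphic to one Einstein nilradical with its pre-Einstein derivation.

\emph{2.} At every point, $\phi$ is a pre-Einstein derivation with simple eigenvalues and the set $\mathbf F$ is the same,
and the projection of the origin to the affine span of $\mathbf F$ lies in the relative interior of the convex hull of
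$\mathbf F$.

\emph{3.} The dimension $n$ exceeds a universal constant, and the filtration is $D\subset TM$, with the weights in the ratio
$1:2$, where $D$ belongs to a certain open and dense set of distributions of rank $q$, $\frac n3\le q\le \frac{2n}3$.
\end{theorem}

In particular, for a generic distribution as in assertion 3 on any closed manifold, $M\times S^1$ is the conformal
infinity of a complete Einstein metric on $M\times \R^2$.

The proof of Theorem~\ref{t:main} follows the perturbation scheme of \cite{GL, Bi}. Its local model is the Riemannian form
of Hervik's nilsoliton black hole \cite{He1, He2}. In the abelian case this is the toral black hole used by Anderson for
Dehn filling \cite{An2}. The difficulty is to invert the linearised Einstein operator for an arbitrary nilsoliton, about
whose curvature little is known; compare \cite{JPW}, where curvature conditions for stability are verified for particular
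families. We overcome it by dimension-free bounds on the bracket of a nilsoliton (Lemma~\ref{l:alg}) and by an explicit
barrier (Lemma~\ref{l:barrier}).

Section~\ref{s:pre} contains the notation and some standard facts. Theorem~\ref{t:main} is proved in
Section~\ref{s:proof}, and Theorem~\ref{t:appl} in Section~\ref{s:appl}.

\section{Preliminaries}
\label{s:pre}

Let $\n$ be a metric nilpotent Lie algebra with the bracket $\mu$ and an orthonormal basis $e_i$. Write
$\ad_i=\ad_{e_i}$, define skew-symmetric operators $J_z$ by $\<J_zu,v\>=\<z,[u,v]\>$, and put
\[
P=\sum\nolimits_i\ad_i\ad_i^*,\qquad Q=\sum\nolimits_i\ad_i^*\ad_i .
\]
With the inner product $\<A,B\>=\Tr AB^*$ on operators, we have $\<Py,z\>=\<J_y,J_z\>$ and $\<Qy,z\>=\<\ad_y,\ad_z\>$.
For an operator $A$, let $\pi(A)\mu=A\mu(\cdot,\cdot)-\mu(A\cdot,\cdot)-\mu(\cdot,A\cdot)$, and let
$|\mu|^2=\sum_{i,j}|\mu(e_i,e_j)|^2$. The Ricci operator satisfies
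\begin{equation}\label{eq:ric}
\ric=\tfrac14P-\tfrac12Q,\qquad \Tr(\ric A)=\tfrac14\<\pi(A)\mu,\mu\>
\end{equation}
(see \cite{H, L1}). A symmetric derivation commutes with $P$ and $Q$.

Let $(M,\gamma)$ be a closed filtered manifold with a graded metric and a fixed splitting. Cover $M$ by finitely many
domains of orthonormal frames $X_i$ with $\phi X_i=\phi_iX_i$, each frame extending to a neighbourhood of the closure of its
domain. The $X_k$-component of $[X_i,X_j]$ vanishes when $\phi_k>\phi_i+\phi_j$. When $\phi_k=\phi_i+\phi_j$, it equals the
structure constant $c_{ij}^k(x)$ of the symbol.

Fix $\delta\in(0,1]$ not exceeding any $\phi_i$, nor any of the positive numbers $\phi_i+\phi_j-\phi_k$. If
$\rho\in(0,1]$ does not depend on the point of $M$, the fields $e_i=\rho^{\phi_i}X_i$ satisfy
\begin{equation}\label{eq:frame}
[e_i,e_j]=\sum\nolimits_k\bigl(c_{ij}^k(x)+O(\rho^\delta)\bigr)e_k,\qquad
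e_i\psi=O(\rho^\delta)\quad\text{for } \psi\in C^\infty(M).
\end{equation}
Each error term is a sum of smooth functions on $M$ multiplied by powers $\rho^\beta$ with $\beta\ge\delta$.

For a Riemannian metric $g$, we write $\Delta=\operatorname{div}\nabla$ on functions. For a symmetric two-tensor $h$, we put
$\<\Ro h,h\>=\sum R_{acbd}h_{ab}h_{cd}$, where $R_{abab}$ is the sectional curvature. Let
$B_gh=-\operatorname{div}h+\frac12d\Tr h$, and consider the Einstein operator in the Bianchi gauge,
\begin{equation}\label{eq:Phi}
\Phi(h)=\Ric_{g+h}+\la(g+h)+\Sym\nabla^{g+h}(B_gh).
\end{equation}
If $E=\Phi(0)=\Ric_g+\la g$, then (see \cite[Chapter I]{Bi})
\begin{equation}\label{eq:L}
L h:=2\Phi'(0)h=\nabla^*\nabla h-2\Ro h+E\circ h+h\circ E .
\end{equation}
Moreover, for any metric $\hat g$ and any one-form $\omega$,
\begin{equation}\label{eq:bianchi}
B_{\hat g}(\Ric_{\hat g}+\la\hat g)=0,\qquad
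2B_{\hat g}\Sym\nabla^{\hat g}\omega=\nabla^*\nabla\omega-\Ric_{\hat g}\omega .
\end{equation}

\section{Proof of Theorem~\ref{t:main}}
\label{s:proof}

\subsection{Necessity}

Suppose $(M,\gamma)$ is the conformal infinity of an Einstein metric $g$, and fix $x\in M$. The frame $e_0=\partial_r$,
$e_i=e^{-r\phi_i}X_i$ is orthonormal for $g_\gamma$, and $[e_0,e_i]=-\phi_ie_i$. For $y$ in a small ball in $\R^{n+1}$, let
$\Psi_t(y)$ be the image of the point $(t,x)$ under the time-one flow of $\sum y_ae_a$.

As $t\to\infty$, the projection to $M$ of the image of $\Psi_t$ shrinks to $x$. By \eqref{eq:frame}, the structure functions
of the frame converge there uniformly to the structure constants of the extension of $\n_x$ by $-\phi$. Along the rays of
the ball, the pulled back coframe solves a linear differential equation whose coefficients are the structure functions.
It follows that $\Psi_t^*g_\gamma$, and hence $\Psi_t^*g$, converges uniformly on a fixed ball to the left-invariant metric
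$g_x$ of that extension.

The metrics $\Psi_t^*g$ have a fixed Einstein constant, and their small balls have almost Euclidean volume. By Anderson's
theorem \cite[Section~3]{An1}, these two properties bound the harmonic radius from below. So a subsequence converges
smoothly, modulo diffeomorphisms, on a smaller ball, and therefore $g_x$ is Einstein. The Ricci operator of $g_x$ equals
$-\Tr\phi^2=-m$ on $e_0$, and $\ric_x-m\phi$ on $\n_x$. This proves assertion 1.

The symbol of $M\times S^1$ is the orthogonal direct sum $\n_x\oplus\R$, and the trace of its weight derivation is $m+1$. So
assertion 1 gives the implication (b)$\Rightarrow$(a). As (c)$\Rightarrow$(b) is trivial, it remains to prove
(a)$\Rightarrow$(c).

\subsection{Dimension-free bounds for nilsolitons}

\begin{lemma}\label{l:alg}
Let $\n$ be a metric nilpotent Lie algebra of dimension $n$ with $\ric=\la(\phi-\id)$, where $\la>0$ and $\phi$ is a positive
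symmetric derivation. Then
\[
P\le4\la,\qquad Q\le4\la,\qquad \phi\le2,\qquad \Tr\phi\ge n/5 .
\]
\end{lemma}

\begin{proof}
We may assume that $\n$ is nonabelian and that $\la=1$. Then
\begin{equation}\label{eq:PQ}
P=2Q+4(\phi-\id),
\end{equation}
so $P$, $Q$ and $\phi$ commute. Let $z$ be a common unit eigenvector, with the eigenvalues $p$, $q$ and $w$ respectively.
Put $J=J_z$ and $S=J^*J=JJ^*$. Then $\Tr S=p$. Since $\phi J+J\phi=wJ$, we also have $\Tr\phi S=\frac12wp$.

The Jacobi identity can be written as
\begin{equation}\label{eq:jac}
J_y\ad_i+\ad_i^*J_y=J_{J_ye_i}\qquad(y\in\n).
\end{equation}
Take $y=z$ and sum the squared norms of both sides over $i$. This gives $2\Tr PS+2\kappa=\Tr PS$, where
$\kappa=\sum_i\Tr(J\ad_iJ^*\ad_i)$. The same cross term appears in the norms of the operators $\xi_i=\ad_iJ+J\ad_i^*$, so
by \eqref{eq:PQ}
\[
\sum\nolimits_i|\xi_i|^2=2\Tr QS+2\kappa=\Tr(2Q-P)S=(4-2w)p .
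\]
Using \eqref{eq:jac} again, we find
\[
\<\xi_i,J_y\>=\<J,\ad_i^*J_y+J_y\ad_i\>=\<Pz,J_ye_i\>=p\,\<y,[e_i,z]\>.
\]
With $y=[e_i,z]$, the Cauchy--Schwarz inequality gives $p^2|[e_i,z]|^2\le\|P\|\,|\xi_i|^2$, where $\|P\|$ is the operator
norm. Summing over $i$, we get $p^2q\le\|P\|(4-2w)p$.

Now choose $z$ with $p=\|P\|$. Then $q\le4-2w$, and so $p=2q+4(w-1)\le4$. Thus $P\le4$, and \eqref{eq:PQ} implies $\phi\le2$
and $Q\le4$.

For the last inequality, let $z$ again be any common unit eigenvector. Put $D=\ad_z$ and $\nu=\pi(D^*)\mu$. Since
$\pi(D)\mu=0$ and $[\phi,D]=wD$, equation \eqref{eq:ric} gives
\[
|\nu|^2=\<\pi([D,D^*])\mu,\mu\>=4\Tr(\phi[D,D^*])=4wq .
\]
We have $\nu(e_i,\cdot)=[D^*,\ad_i]-\ad_{D^*e_i}$. The Killing form of $\n$ vanishes, so
\[
\sum\nolimits_i\<\nu(e_i,\cdot),\ad_{Je_i}^*\>=\sum\nolimits_i\Tr\bigl(D^*\ad_{[e_i,Je_i]}\bigr)
=\sum\nolimits_i\<Qz,[e_i,Je_i]\>=pq .
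\]
Also $\sum_i|\ad_{Je_i}|^2=\Tr QS\le4p$. Hence $(pq)^2\le16\,wpq$, that is, $pq\le16w$.

If $w\le\frac12$, then $q\ge1$ by \eqref{eq:PQ}, and so $p\le16w$. If $w\ge\frac12$, then $p\le4\le8w$. Therefore
$P\le16\phi$. Finally, $\Tr P=\Tr Q$ and \eqref{eq:PQ} give $4(n-\Tr\phi)=\Tr P\le16\Tr\phi$.
\end{proof}

\subsection{The model metric and the barrier}

From now on we assume (a), so that $\la=m+1$. By Lemma~\ref{l:alg}, $\la>n/5$. In this subsection, $C$ denotes universal
constants, and we suppose that $m \ge 1$.

On $\R^2$ with the polar coordinates $(r,\theta)$, define
\[
s=\frac1{\cosh(\la r/2)},\qquad v=s^{-2/\la},\qquad f=\frac2\la\,v',\qquad a=\frac{v'}v,\qquad b=\frac{f'}f .
\]
The function $v$ is even, and $f$ is odd with $f'(0)=1$. A direct computation gives
\begin{equation}\label{eq:ab}
a^2=1-s^2,\quad a'=\tfrac12\la s^2,\quad ab=a'+a^2,\quad ma+b=\la\coth\la r,\quad f''/f=\la-mab .
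\end{equation}
Let $N_x$ be the simply connected group with the Lie algebra $\n_x$. The \emph{model} at $x$ is the smooth metric
\begin{equation}\label{eq:model}
dr^2+f^2d\theta^2+\gamma_x(v^\phi\cdot,v^\phi\cdot)\qquad\text{on }\R^2\times N_x .
\end{equation}

\begin{lemma}\label{l:curv}
The metric \eqref{eq:model} is Einstein, with the constant $-\la$. For a universal constant $C_0$, it satisfies
$2\<\Ro h,h\>\le U|h|^2$, where
\[
U=\max\Bigl\{\bigl(\la^2-\tfrac12\la\bigr)s^2,\ \tfrac45\la^2s^2+C_0\la\Bigr\}+C_0\sqrt\la .
\]
\end{lemma}

\begin{proof}
Use the orthonormal frame $e_0=\partial_r$, $e_\theta=f^{-1}\partial_\theta$, $e_i=v^{-\phi_i}X_i$, where the $X_i$ are
left-invariant. As $v^\phi$ is an automorphism, the $e_i$ have the structure constants $c_{ij}^k$ of $\n_x$. Let $\nabla$
and $R^N$ be the connection and the curvature of $N_x$. By \eqref{eq:ab} and the Gauss, Codazzi and Riccati equations, the
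only nonzero components of the curvature, up to symmetries, are
\begin{gather*}
R_{0\theta0\theta}=-1+\tfrac12m(m-1)s^2,\\
R_{0j0j}=-\tfrac12\la s^2\phi_j-a^2\phi_j^2,\qquad R_{\theta j\theta j}=-\tfrac12\la s^2\phi_j-a^2\phi_j,\\
R_{0ijk}=\pm a\bigl((\nabla_j\phi)_{ki}-(\nabla_k\phi)_{ji}\bigr),\qquad
R_{ijkl}=R^N_{ijkl}-a^2(\phi_{ik}\phi_{jl}-\phi_{il}\phi_{jk}).
\end{gather*}
Taking the traces and using \eqref{eq:sol}, $\Tr\phi^2=\Tr\phi=m$ and $\Tr(\phi\ad_j)=0$, we obtain the Einstein equation.

We next estimate $R^N$. In any orthonormal basis for $\n_x$, put $\Gamma_{ijk}=\<\nabla_ie_j,e_k\>$ and
$t_{ijk}=(c_{ij}^k)^2+(c_{jk}^i)^2+(c_{ki}^j)^2$. The array $t_{ijk}$ is symmetric, and $\Gamma_{ijk}^2\le\frac34t_{ijk}$.
By Lemma~\ref{l:alg}, $\sum_{j,k}t_{ijk}=P_{ii}+2Q_{ii}\le12\la$. In particular, the contraction of $\Gamma$ with a unit
vector, in any of the three arguments, has norm at most $3\sqrt\la$.

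Let $\eta$ be a symmetric form on $\n_x$, and choose the basis so that $\eta$ is diagonal, with the entries $\eta_i$. Since
\[
R^N_{ijij}=\<\nabla_ie_j,\nabla_je_i\>-\<\nabla_ie_i,\nabla_je_j\>-\sum\nolimits_kc_{ij}^k\Gamma_{kji},
\]
we get
\begin{equation}\label{eq:RN}
\<\Ro^N\eta,\eta\>\le-\Bigl|\sum\nolimits_i\eta_i\nabla_ie_i\Bigr|^2+2\sum\nolimits_{i,j,k}t_{ijk}|\eta_i\eta_j|
\le24\la|\eta|^2 .
\end{equation}

Now return to the eigenbasis of $\phi$. Write $h=h'+h''$, where $h'$ is the $2\times2$ block of $h$ on $e_0,e_\theta$, and
let $\eta=(h_{ij})$ be the block on $\n_x$. Then
\begin{align*}
\<\Ro h,h\>={}&2R_{0\theta0\theta}\det h'
+2\sum_{\alpha\in\{0,\theta\}}\sum_jR_{\alpha j\alpha j}(h_{\alpha\alpha}h_{jj}-h_{\alpha j}^2)
+4\sum R_{0jik}h_{0i}h_{jk}\\
&+\<\Ro^N\eta,\eta\>-a^2(\Tr\phi\eta)^2+a^2\Tr(\phi\eta\phi\eta).
\end{align*}
We bound these terms using $0<\phi\le2$ and $\Tr\phi^2=m$.
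\begin{itemize}
\item The first term is at most $(\frac12m(m-1)s^2+1)|h'|^2$.
\item The terms containing $h_{\alpha\alpha}h_{jj}$ add up to at most
\[
-\la s^2\Tr h'\Tr\phi\eta+C\sqrt\la\,|h'||h''|\le(\la s^2\sqrt{2m}+C\sqrt\la)|h'||h''| .
\]
\item All the other terms add up to at most $C\la|h''|^2$, by \eqref{eq:RN} and the bound on the contractions of $\Gamma$.
\end{itemize}
Hence
\[
2\<\Ro h,h\>\le s^2\Bigl(m(m-1)|h'|^2+2\la\sqrt{2m}\,|h'||h''|\Bigr)+C\la|h''|^2+C\sqrt\la\,|h|^2 .
\]
It remains to observe that $2\la\sqrt{2m}\,|h'||h''|\le\frac52\la|h'|^2+\frac45\la m|h''|^2$ and that
$m(m-1)+\frac52\la=\la^2-\frac12\la+2$.
\end{proof}

By \eqref{eq:ab}, the Laplacian of the model acts on functions of $r$ as
\begin{equation}\label{eq:lap}
\Delta=\partial_r^2+\la\coth(\la r)\,\partial_r,\qquad\text{so that}\qquad
-\Delta s^2=\la^2s^4,\quad-\Delta s=\tfrac14\la^2(s+s^3).
\end{equation}
Thus the leading term $\la^2s^2$ of $U$ is exactly critical for $-\Delta$. The next lemma exploits the margin
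$\frac12\la s^2$.

\begin{lemma}\label{l:barrier}
If $\la$ exceeds a universal constant, the function $u=s^2+\frac s{2\la}$ satisfies $-\Delta u-Uu\ge2u$.
\end{lemma}

\begin{proof}
By \eqref{eq:lap}, $-\Delta u=\la^2s^4+\frac18\la(s+s^3)$. For $0<s\le1$, we therefore have
\begin{align*}
-\Delta u-\bigl(\la^2-\tfrac12\la\bigr)s^2u&\ge\tfrac18\la s\,(1-3s^2+4s^3)\ge\tfrac3{32}\la s,\\
-\Delta u-\bigl(\tfrac45\la^2s^2+C_0\la\bigr)u&\ge\la s\Bigl(\tfrac18+\tfrac15\la s^3-(C_0+1)s-\tfrac{C_0}{2\la}\Bigr).
\end{align*}
The minimum of $\frac15\la s^3-(C_0+1)s$ over $s\ge0$ tends to zero as $\la\to\infty$. So for large $\la$, the second
expression is also at least $\frac3{32}\la s$. As $u\le2s$, we obtain
$-\Delta u-Uu\ge(\frac3{64}\la-C_0\sqrt\la)u$, and the claim follows.
\end{proof}

We choose $n_0\ge5$ so that Lemma~\ref{l:barrier} applies whenever $\la>n_0/5$. All the constants below may depend on
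$(M,\gamma)$, but not on $\ve$.

\subsection{The approximate solution}

For a small $\ve>0$, put $\rho=\ve/v$ and define a complete metric on $X=\R^2\times M$ by
\[
g_\ve=dr^2+f^2d\theta^2+\gamma(\rho^{-\phi}\cdot,\rho^{-\phi}\cdot).
\]
As $r\to\infty$, we have $a\to1$ and $f/v\to2/\la$. Taking $\log(v/\ve)$ as the new radial coordinate, we see that the
conformal infinity of $g_\ve$ is $(M\times S^1,\gamma+\ell^2d\theta^2)$, with $\ell=2\ve/\la$.

Complete the fields $e_i=\rho^{\phi_i}X_i$ to an orthonormal frame by $e_0,e_\theta$, or, near $r=0$, by a smooth
orthonormal frame on $\R^2$. The curvature and its covariant derivatives are universal polynomials in the structure
functions of the frame and their derivatives along the frame. By \eqref{eq:frame}, their values at a point over $x\in M$
differ by $O(\rho^\delta)$ from the values for the model at $x$. Consequently:
\begin{itemize}
\item the curvature of $g_\ve$ and each of its derivatives are bounded uniformly in $\ve$;
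\item the tensor $E=\Ric_{g_\ve}+\la g_\ve$ and each of its derivatives are $O(\ve^\delta e^{-\delta r})$;
\item for small $\ve$, the operator \eqref{eq:L} of the metric $g_\ve$ satisfies
\begin{equation}\label{eq:Lbound}
\<Lh,h\>\ge\<\nabla^*\nabla h,h\>-(U+1)|h|^2 .
\end{equation}
\end{itemize}
Furthermore, the volume form of $g_\ve$ is a constant multiple of $fv^m\,dr\,d\theta\,d\mathrm{vol}_\gamma$. So
\eqref{eq:lap} and Lemma~\ref{l:barrier} hold for $g_\ve$ with no error terms.

The tensor $E$ need not decay as fast as $u$, which is comparable to $e^{-\la r/2}$. We correct this first. Denote by
$\cO^\beta$ the set of families $T_\ve$ of rotation-invariant tensors on $\{r\ge1\}$ whose components in the frames
$e_0,e_\theta,e_i$ are $O(\ve^\delta e^{-\beta r})$, together with each of their derivatives in $r$ and in the local
coordinates of $M$. Then $E\in\cO^\delta$. Let $\Phi$ be the operator \eqref{eq:Phi} for $g=g_\ve$.

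\begin{lemma}\label{l:approx}
There exists $h_0\in\cO^{\delta/2}$, vanishing for $r\le2$, such that $\Phi(h_0)\in\cO^{\la/2}$.
\end{lemma}

\begin{proof}
Suppose $h\in\cO^{\delta/2}$ vanishes for $r\le2$ and $\Phi(h)\in\cO^\beta$, with $\beta\ge\delta$. This holds for $h=0$ and
$\beta=\delta$. It suffices to find $k\in\cO^{\beta-\delta/4}$, vanishing for $r\le2$, with
$\Phi(h+k)\in\cO^{\beta+\delta/4}$. Finitely many such steps then give $h_0$.

The components of $\Phi(h)$ are smooth functions of the structure functions, of the components of $h$, and of their
derivatives along the frame. So for any $k\in\cO^{\beta-\delta/4}$ and small $\ve$,
\[
\Phi(h+k)\equiv\Phi(h)+\tfrac12Lk\pmod{\cO^{\beta+\delta/4}}.
\]
The field $e_\theta$ annihilates the components of $k$, each $e_i$ improves their decay by the factor $e^{-\delta r}$, and
$a-1$ and $b-1$ decay like $e^{-\la r}$. Hence, modulo $\cO^{\beta+\delta/4}$, in each of our frames $Lk$ equals
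\[
I(x,\partial_r)k=-\partial_r^2k+I_1(x)\partial_rk+I_0(x)k,
\]
where the matrices $I_0,I_1$ are smooth in $x$ and do not depend on $r$ or $\ve$.

The polynomial $\det I(x,\zeta)$ has a constant nonzero leading coefficient. So every point of $M$ has a neighbourhood for
which there is $\beta'\in(\beta-\frac\delta4,\beta)$ such that no root lies on the line $\operatorname{Re}\zeta=-\beta'$.
After shrinking the neighbourhood, the matrix $I(x,-\beta'+i\xi)^{-1}$ and each of its $x$-derivatives are bounded
uniformly in $\xi\in\R$.

Let $\chi(r)$ be a cut-off function equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. By a finite partition of unity on $M$,
write $-2\chi\Phi(h)$ as a sum of tensors $T$, each supported over one such neighbourhood. The function $e^{\beta'r}T$ and
each of its derivatives have norm $O(\ve^\delta)$ in $L^2(\R,dr)$. Applying the Fourier transform in $r$, we solve
$I(x,\partial_r)k_T=T$, with $e^{\beta'r}k_T$ satisfying the same bounds. By the Sobolev inequality, $k_T\in\cO^{\beta'}$.

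The equation contains no derivatives in $x$, so $k_T$ is supported over the same subset of $M$ as $T$. The tensor
$k=\chi\sum_Tk_T$ has the required properties.
\end{proof}

\subsection{The exact solution}

The uniform curvature bounds give a radius, independent of $\ve$, such that on the balls of that radius in the tangent
spaces the pulled back metrics are bounded in every $C^j$ and uniformly equivalent to the Euclidean one. Let $\|h\|_j$ be the
supremum, over the points of $X$, of the $C^{j,1/2}$-norm of the pull-back of $h$ to such a ball, divided by the value of
$u$ at the centre. Let $\mathcal B_j$ be the corresponding Banach space. The interior Schauder estimates on these balls are
uniform in $\ve$.

\begin{lemma}\label{l:inverse}
For small $\ve$, the operator $L:\mathcal B_2\to\mathcal B_0$ is invertible, and its inverse is bounded uniformly in $\ve$.
\end{lemma}

\begin{proof}
Let $h$ be defined on the compact domain $X_R=\{r\le R\}$ and vanish on its boundary. Suppose that $K=\max|h|/u$ is
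positive. At a point where the maximum is attained, $-\Delta|h|\ge-K\Delta u$. By \eqref{eq:Lbound}, Kato's inequality and
Lemma~\ref{l:barrier}, at that point
\[
|Lh|\ge-\Delta|h|-(U+1)|h|\ge K\bigl(-\Delta u-(U+1)u\bigr)\ge Ku .
\]
Thus $\sup|h|/u\le\sup|Lh|/u$.

The Dirichlet problem for $L$ on $X_R$ has index zero, so it is uniquely solvable. Given $T\in\mathcal B_0$, solve $Lh=T$ on
$X_R$ and let $R\to\infty$. By the Schauder estimates, a subsequence converges to a solution on $X$ with
$\|h\|_2\le C\|T\|_0$.

To prove injectivity, put $\tilde u=uv^\kappa$, with $\kappa>0$. The functions $|\nabla\log u|$, $|\nabla\log v|$ and
$\Delta\log v$ are bounded, so $-\Delta\tilde u-(U+1)\tilde u>0$ when $\kappa$ is small. For $h\in\mathcal B_2$, the ratio
$|h|/\tilde u$ tends to zero at infinity, and hence attains its maximum. If $Lh=0$, the above argument shows that this
maximum is zero.
\end{proof}

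By Lemma~\ref{l:approx}, $\|\Phi(h_0)\|_0\le C\ve^\delta$, and the unweighted $C^3$-norm of $h_0$ is $O(\ve^\delta)$. As $u$
is bounded, for small $\|h\|_2$ the operator $2\Phi'(h_0+h)-L:\mathcal B_2\to\mathcal B_0$ has norm at most
$C(\ve^\delta+\|h\|_2)$. So for small $\ve$, the map
\[
h\mapsto h-2L^{-1}\Phi(h_0+h)
\]
is a contraction of a ball of radius $O(\ve^\delta)$ in $\mathcal B_2$. Its fixed point satisfies $\Phi(h_0+h)=0$, and is
smooth by elliptic regularity.

Put $\hat g=g_\ve+h_0+h$ and $\omega=B_{g_\ve}(h_0+h)$. The metric $\hat g$ is uniformly $C^2$-close to $g_\ve$. It is
therefore complete, has bounded curvature, and satisfies $\Ric_{\hat g}\le-\frac12\la\hat g$.

Applying $B_{\hat g}$ to the equation $\Phi(h_0+h)=0$ and using \eqref{eq:bianchi}, we get
$\nabla^*\nabla\omega=\Ric_{\hat g}\omega$. Hence $\Delta|\omega|^2\ge\la|\omega|^2$, with the norm and the Laplacian of
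$\hat g$. As $\omega\to0$ at infinity, the maximum principle gives $\omega=0$. So $\Ric_{\hat g}=-\la\hat g$.

Finally, $|\hat g-g_\ve|=O(e^{-\delta r/2})$, so $\hat g$ has the same conformal infinity as $g_\ve$. This proves (c) and
completes the proof of Theorem~\ref{t:main}. \qed

\section{Nilsoliton structures on filtered manifolds}
\label{s:appl}

In this section, we prove Theorem~\ref{t:appl}. We first show that the existence of a nilsoliton structure is a local
question.

Fix $\la>0$ and a point $x\in M$. The graded inner products $\gamma=\bigoplus\gamma_i$ on $\n_x$ form a simply connected
symmetric space of nonpositive curvature. Its geodesics are the curves $\gamma(e^{tA}\cdot,e^{tA}\cdot)$, where $A$ is
symmetric and commutes with $\phi$. Taking determinants in a fixed graded basis, consider the function
\[
G(\gamma)=\tfrac14|\mu|_\gamma^2-\la\sum\nolimits_i(w_i-1)\log\det\gamma_i .
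\]
Along a geodesic, $G$ is a nonnegative combination of exponentials plus an affine function, so it is convex. By
\eqref{eq:ric}, its derivative in the direction $A$ is $2\Tr\bigl((\ric_x-\la(\phi-\id))A\bigr)$. As $\ric_x$ commutes with
$\phi$, the solutions of \eqref{eq:sol} at $x$ are exactly the minima of $G$. They form a closed convex set.

Smooth local solutions of \eqref{eq:sol} can therefore be glued together by taking, at every point, their centre of mass
with the weights given by a partition of unity.

\subsection{Constant and simple symbols}

By \cite[Theorem 1]{N2}, a pre-Einstein derivation is unique up to an automorphism, and the Einstein derivation of an
Einstein nilradical is a positive multiple of a pre-Einstein derivation. So if $\n_x$ is an Einstein nilradical with the
pre-Einstein derivation $\phi$, then \eqref{eq:sol} has a solution at $x$.

In case 1, the structure constants in a local graded frame define a smooth map into a single orbit of the group of graded
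linear transformations. This orbit is an embedded submanifold, and the orbit map has local sections. So the frame can be
chosen to have constant $c_{ij}^k$, and a solution at one point extends to a neighbourhood.

In case 2, every symbol is an Einstein nilradical by \cite[Theorem 1]{N1}, so $G$ attains its minimum at every point. If
$e^{y_i}$ are the lengths of the vectors of a local eigenframe, then
\[
G=\tfrac14\sum\nolimits_{i,j,k}c_{ij}^k(x)^2e^{-2(y_i+y_j-y_k)}-2\la\sum\nolimits_i(\phi_i-1)y_i .
\]
In the directions orthogonal to $\mathbf F$, this function is affine and bounded below, hence constant. On the linear span
of $\mathbf F$, which does not depend on $x$, its Hessian is positive definite. The minimum point in that span is thus
unique, and it depends smoothly on $x$ by the implicit function theorem.

\begin{example}
Assertion 1 covers all contact and quaternionic contact structures. It also covers every Engel structure
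$D\subset[D,D]\subset TM$ on a closed four-manifold. Choose a line field $F_1\subset D$ transverse to the characteristic
line field, and give $F_1\subset D\subset[D,D]\subset TM$ the weights $\frac13,\frac23,1,\frac43$. The symbol is the filiform
algebra $[e_1,e_2]=e_3$, $[e_1,e_3]=e_4$. It is an Einstein nilradical, and $\phi$ is its pre-Einstein derivation.
\end{example}

\subsection{Generic distributions}

Let $V$ and $Z$ be real vector spaces of dimensions $q$ and $p=n-q$, where $\frac n3\le q\le\frac{2n}3$. Call a bracket
$\mu\in\Lambda^2V^*\otimes Z$ \emph{stable} if the function $g\mapsto|g.\mu|$ is proper on
$\mathrm{SL}(V)\times\mathrm{SL}(Z)$. This condition does not depend on the choice of the inner products. It is
semialgebraic and is invariant under $\mathrm{GL}(V)\times\mathrm{GL}(Z)$.

By convexity, $\mu$ is stable if and only if $|e^{tA}.\mu|\to\infty$ as $t\to+\infty$, for every nonzero pair $A$ of
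traceless symmetric operators on $V$ and $Z$. By convexity and the compactness of the unit sphere of such pairs, stability
is an open condition.

For a stable $\mu$, the function $|\mu|^2$ is proper and has a positive definite Hessian on the space of pairs of inner
products with given volume forms. So it has a unique minimum, which depends smoothly on $\mu$. By \eqref{eq:ric}, at the
minimum $\ric$ is scalar on $V$ and on $Z$, with the values $-|\mu|^2/2q$ and $|\mu|^2/4p$. This operator is a positive
multiple of $\phi-\id$, where $\phi$ has the weights $w=\frac{q+2p}{q+4p}$ and $2w$. After scaling, we obtain a solution of
\eqref{eq:sol} depending smoothly on $\mu$.

That a typical bracket is an Einstein nilradical is known \cite{Eb, N2}. We need stability at \emph{every} point of $M$, and
this requires a bound on the codimension.

\begin{lemma}\label{l:codim}
For large $n$, the set of brackets which are not stable has codimension greater than $n$.
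\end{lemma}

\begin{proof}
Suppose $\mu$ is not stable. Then there are bases $e_i$ for $V$ and $z_k$ for $Z$, and two families of numbers $a_i$ and
$b_k$, each with zero sum and not both zero, such that $c_{ij}^k=0$ whenever $a_i+a_j+b_k>0$. Scale them so that the larger
of the mean values of $|a_i|$ and of $|b_k|$ equals $1$. In each family, at most one tenth of the numbers are less than
$-10$. There are three cases.

\emph{Case 1: some $a_i>20$.} Then the rank of $\ad_{e_i}$ is at most $d=\lfloor n/10\rfloor$. The brackets having a nonzero
vector of $V$ with this property form a set of codimension at least $(q-1-d)(p-d)-(q-1)$.

\emph{Case 2: some $b_k>20$.} Then the corresponding two-form vanishes on a subspace of codimension at most $q/10$, so its
kernel has dimension at least $d=\lceil4q/5\rceil$. The brackets for which some nonzero element of $Z^*$ has this property
form a set of codimension at least $\binom d2-(p-1)$.

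\emph{Case 3: all the numbers are at most $20$.} As the sums vanish, in each family the proportion of the numbers which are
at least $-\frac1{10}$ is at least $\frac1{201}$. In a family with the mean absolute value $1$, the mean of the positive
parts is $\frac12$, so the proportion of the numbers greater than $\frac14$ is at least $\frac1{80}$.

Whichever of the two families has the mean absolute value $1$, we obtain a subspace $V_1\subset V$ of dimension at least
$d=\lceil q/201\rceil$ and a subspace of $Z^*$ of dimension at least $p/201$ whose two-forms all vanish on $V_1$. Such
brackets form a set of codimension at least $\frac p{201}\binom d2-\frac14(p^2+q^2)$.

Each of the three bounds grows at least quadratically in $n$.
\end{proof}

A distribution $D$ of rank $q$ is a section of a Grassmann bundle over $M$. Its symbol
$\Lambda^2D_x\to T_xM/D_x$ is determined by its $1$-jet at $x$. For a fixed subspace $D_x$, the map sending the jet to the
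symbol is affine and surjective. By Lemma~\ref{l:codim}, the jets whose symbol is not stable form a closed set which is
locally a finite union of submanifolds of codimension greater than $\dim M$.

By Thom's transversality theorem, the distributions whose jets avoid this set are dense in the $C^\infty$-topology. They
also form an open set, as $M$ is compact. Each of them has a stable symbol at every point, and hence a nilsoliton structure.
This proves assertion 3 and completes the proof of Theorem~\ref{t:appl}. \qed

\end{document}
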